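\documentclass[12pt, fleqn]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Disc}{\overline{\mathbb{D}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tg}{\widetilde{g}}

\title{Chirality and Boundary Rigidity in 2d}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
In this article we show that a smooth metric on a surface, Riemannian or
Lorentzian, is determined near a strictly convex boundary point by the way it
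scatters short geodesics, and that the local geodesic ray transform is injective.
Results of this kind were known in dimension three and above, and for
real-analytic surfaces.
We work on the space of geodesics, where we construct an algebra of
\emph{chiral} first integrals, and we prove that chirality propagates from the
outside of a convex region to its inside.
Finally, we show that a globally hyperbolic plane without timelike conjugate
points is determined within any compact set, up to isometry, by its metric and
time separation function outside that set.
\end{abstract}

\section{Introduction}

The boundary rigidity problem \cite{Mic81} asks whether the geometry of a region
can be recovered from the geodesics which cross it, when these are observed only
as they enter and leave.
Its linearisation asks whether a function, or a tensor field, can be recovered
from its integrals along geodesics.

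Uniqueness is usually obtained in one of two ways.
The first is to integrate an energy identity over the unit tangent bundle.
This goes back to Muhometov \cite{Muh77}, and underlies the theorem of Pestov and
Uhlmann \cite{PU05} that simple Riemannian surfaces are boundary rigid.
It requires data for \emph{all} geodesics.

The second way is microlocal.
Uhlmann and Vasy \cite{UV16} inverted the ray transform near a strictly convex
boundary point using only short geodesics, and with Stefanov \cite{SUV21} they
proved local boundary rigidity at such a point.
These theorems require dimension at least three.
On a surface, a covector is conormal to just one geodesic, so the short geodesics
detect only a narrow cone of singularities.
For real-analytic metrics this can be overcome by analytic microlocal analysis
\cite{BQ87, Kri09, MST23}.
On the other hand, Boman \cite{Bom93} showed that uniqueness can fail for
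straight lines once a smooth positive weight is allowed.
To our knowledge, both the linear and the non-linear local problem have remained
open for smooth surfaces (see \cite[Chapter~15]{PSU23}).

Neither method is suited to a 2d spacetime, where the time separation function
only sees the timelike geodesics.
Andersson, Dahl and Howard \cite{ADH96} proved that a compactly supported
perturbation of the Minkowski plane without timelike conjugate points is flat.
For general pairs of surfaces with spacelike boundary, maximising geodesics and
equal boundary data, they showed that the conformal classes and the areas agree.
This leaves the conformal factor undetermined.
Later results assume additional structure, such as analyticity \cite{LOY16} or
stationarity \cite{UYZ21}.

We borrow the term \emph{chiral} from Crawford, Rejzner and
Vicedo \cite{CRV22}.
There, chiral fields live on the space of null geodesics rather than on
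spacetime, and their observables form an algebra owing to a condition on the
signs of frequencies.
An identification of null geodesics is then extended to spacetime by regarding
each event as the intersection of two of them.
We use this construction in Proposition~\ref{prop:conformal}, but work mainly on
the space of \emph{all} geodesics.
A function on this space is called chiral at a point if it has only positive
frequencies on the circle of geodesics through that point.
We prove that chirality outside a convex region implies chirality inside it
(Theorem~\ref{thm:propagation}), and we deduce the following for smooth metrics.
\begin{itemize}
  \item The local ray transform at a strictly convex point of a surface is
        injective on functions, and injective up to the usual gauge on tensors
        (Theorem~\ref{thm:ray}).
  \item The local scattering data determine the metric near such a point, in
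        either signature (Theorem~\ref{thm:scattering}).
        In particular, the local boundary rigidity theorem of \cite{SUV21} holds
        in dimension two (Corollary~\ref{cor:riemannian}).
  \item In a globally hyperbolic plane without timelike conjugate points, the
        metric and time separation outside a compact set determine the metric
        inside it, including the conformal factor (Theorem~\ref{thm:lorentzian}).
\end{itemize}

Several of our tools have a history.
What we call chiral is known in inverse problems as \emph{fibrewise holomorphic},
and our construction of such first integrals follows the strategy of \cite{PU05}.
Their interpretation as coordinates on a twistor space, in which points become
holomorphic discs, is due to LeBrun and Mason \cite{LM02} and to Bohr and
Paternain \cite{BP23}.
A Riemannian counterpart of Proposition~\ref{prop:coordinates} is contained in
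\cite{BMP24}.
For straight lines, Fujiwara, Sadiq and Tamasan \cite{FST22} solved the local
problem with attenuation by working along the chord which closes a boundary arc.
The step which allows us to treat curved geodesics is an approximation result
along such a chord, Proposition~\ref{prop:density}.
Its proof adapts the method of H\"ormander and Wermer \cite{HW68}, in the
weighted form used by Berndtsson \cite{Ber06}.

\section{Chiral First Integrals}

We begin in the plane, writing points $z = x + iy$ and tangent vectors
$v = v^1 + i v^2$ as complex numbers.
The direction of $v = |v| e^{i\theta} \neq 0$, without its orientation, is
recorded by $\mu = v / \bar{v} = e^{2i\theta}$.
For a function $U(z, v)$ we denote by $U_n(z)$ the Fourier coefficients of
$\theta \mapsto U(z, e^{i\theta})$, and by $\oint U$ the integral of this function
over the circle.

\begin{definition}
  A function $U(z, v)$ has \emph{weight} $m \in \mathbb{Z}$ if
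  $U(z, tv) = t^m U(z, v)$ for all real $t \neq 0$.
  It is \emph{chiral} at $z$ if $U_n(z) = 0$ for all $n < -m$.
  Equivalently, $\bar{v}^{-m} U(z, v)$ extends to a holomorphic function of $\mu$
  on the unit disc $\mathbb{D}$.
\end{definition}

The following properties are immediate.
\begin{itemize}
  \item[(C1)] Products of chiral functions are chiral, and so are homogeneous
        polynomials in $v^1, v^2$.
  \item[(C2)] A function $U$ of weight $-2$ is chiral if and only if
        $\oint U \mu^n = 0$ for all $n \geq 0$.
  \item[(C3)] A real chiral function of weight $m$ is a polynomial in $v^1, v^2$.
        It vanishes if $m < 0$.
  \item[(C4)] If $U$ is chiral of weight $0$ and $A \in \mathrm{SL}_2(\R)$, then
        $U(z, Av)$ is chiral, as $A$ acts on $\mu$ by an automorphism of
        $\mathbb{D}$.
\end{itemize}

The geodesic flow of a torsion-free connection is generated by
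\begin{equation}
  \label{eq:spray}
  X = v^i \partial_{x^i} - \Gamma^i_{jk} v^j v^k \partial_{v^i}
    = v \partial_z + \bar{v} \partial_{\bar{z}}
      - G \partial_v - \bar{G} \partial_{\bar{v}},
\end{equation}
where $G$ is a quadratic form in $v, \bar{v}$ which depends linearly on $\Gamma$.
A \emph{first integral} is a solution of $XU = 0$.
For the flat connection, both $v$ and $L = \mathrm{Im}(\bar{z} v)$ are first
integrals, and from them we can form the chiral first integrals
\begin{equation}
  \label{eq:flat}
  e^\flat = \frac{1}{\bar{v}}, \qquad
  P^\flat = \frac{v}{\bar{v}} = \mu, \qquad
  W^\flat = \frac{L}{\bar{v}} = \frac{\bar{z} \mu - z}{2i},
\end{equation}
of weights $-1$, $0$ and $0$.
The aim of this section is to show that they survive a small perturbation of the
connection.

\subsection{Spaces of Geodesics}

\begin{definition}
  A \emph{nearly flat family} is a family of torsion-free connections on $\R^2$
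  whose symbols $\Gamma_\epsilon$ are supported in a fixed disc and tend to $0$ in
  $C^\infty$ as $\epsilon \to 0$.
\end{definition}

Statements about such a family are always meant for sufficiently small
$\epsilon$, and we suppress this index.
Convergence refers to $\epsilon \to 0$, with $|v| = 1$ and $z$ in a compact set.

Each geodesic is almost straight, and coincides with a straight line in its far
past and in its far future.
Let $\Lambda$ and $\mathcal{L}$ be the averages of the values taken by $v$ and $L$
on these two lines.
They are smooth first integrals of weight $1$, the averaging being what makes
them odd in $v$, and they converge to $v$ and $L$.
We set
\begin{equation}
  \Theta = \arg \Lambda, \qquad b = \mathcal{L} / |\Lambda|.
\end{equation}
The map from the incoming line to $(\Theta, b)$ is close to the identity, and is
the identity on distant lines.
Hence $(\Theta, b)$ are global coordinates on the cylinder of oriented geodesics.
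Reversal of orientation acts by $(\Theta, b) \mapsto (\Theta + \pi, -b)$.

For fixed $z$, the map $\theta \mapsto \Theta(z, e^{i\theta})$ is a diffeomorphism
of the circle.
The geodesics through $z$ therefore form a graph $b = \beta(z, \Theta)$, which we
call the \emph{pencil} of $z$, and $\beta$ converges to
$\mathrm{Im}(\bar{z} e^{i\Theta})$.
The exponential maps also converge to the flat ones, so two distinct points of a
given compact set lie on a unique geodesic.

\subsection{Chiral Coordinates}

Let $B$ be the disc $|z| < 10$, and fix an integer $k \geq 20$.

\begin{proposition}
  \label{prop:coordinates}
  For a nearly flat family, there are chiral first integrals $e, P, W$ over $B$, of
  weights $-1, 0, 0$, which converge to \eqref{eq:flat}.
  More precisely, $\bar{v} e$, $P$ and $W$ converge in $C^k(B \times \Disc)$.
  In particular, $1/e$ is also chiral.
\end{proposition}

\begin{proof}
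  It suffices to deform each of the weight $-1$ functions
  $e^\flat$, $e^\flat P^\flat$, $e^\flat W^\flat$, and then to take quotients.
  Let $w^\flat$ be one of these three.

  Any $w$ of weight $-1$ has only odd Fourier modes, so it splits as $w_+ + w_-$
  into positive and negative modes.
  The first part,
  $w_+ = \sum_{j \geq 0} w_{2j+1} v^j \bar{v}^{-j-1}$, is chiral.
  Applying \eqref{eq:spray} term by term, we see that $X w_+$ has no negative modes,
  and that its zero mode is
  \begin{equation}
    \label{eq:defect}
    \mathcal{D} w := \partial_{\bar{z}} w_1 + a w_1 + a' w_3,
  \end{equation}
  where $a$ and $a'$ are linear in $\Gamma$.
  As $X$ is real, $X w_-$ has no positive modes.
  Hence, if $Xw = 0$, then $X w_+ = - X w_-$ is equal to $\mathcal{D} w$.
  We therefore look for a first integral $w$, close to $w^\flat$, such that
  $\mathcal{D} w = 0$ on $B$.

  Replacing $v$ and $L$ by $\Lambda$ and $\mathcal{L}$ in the formula for
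  $w^\flat$ gives a first integral $w^*$ which converges to $w^\flat$ in $C^\infty$.
  Thus $\mathcal{D} w^* \to 0$.
  To remove this error we use, for compactly supported $\psi$, the first integral
  of weight $-1$
  \begin{equation}
    w[\psi] := \frac{1}{|\Lambda|} \int_{\R^2}
      \mathrm{sgn}\big( b - \beta(z', \Theta) \big) \, \psi(z') \,\dd^2 z'.
  \end{equation}
  Using $\beta(\cdot, \Theta)$ as one of the integration variables shows that
  $\| w[\psi] \|_{C^j} \leq C_j \| \psi \|_{C^j}$ for $\psi$ supported in a fixed
  compact set.

  For fixed $z \neq z'$, the argument of $\mathrm{sgn}$ vanishes only for the two
  directions at $z$ which are tangent to the geodesic through $z'$.
  Hence, for odd $n$, the operator $\psi \mapsto w[\psi]_n$ has the kernel
  \begin{equation}
    K_n(z, z') = \frac{1}{\pi} \int_{\theta_*}^{\theta_* + \pi}
      \frac{e^{-in\theta}}{|\Lambda(z, e^{i\theta})|} \,\dd\theta,
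  \end{equation}
  where $\theta_*$ is the direction in which the geodesic from $z'$ arrives at $z$.
  Write $z - z' = r e^{i\omega}$.
  The vector $- \exp_z^{-1}(z') / r$ is smooth in $(z, r, \omega)$ up to $r = 0$,
  hence so are $\theta_*$ and $K_n$, and they converge in $C^\infty$ to their flat
  values.
  By \eqref{eq:defect}, the operator $T \psi := \mathcal{D} w[\psi]$ then has a
  kernel $A(z, r, \omega) / r$, with $A$ smooth and convergent in $C^\infty$.
  Locally, such a kernel defines a pseudodifferential operator of order $-1$, each
  of whose symbol seminorms is controlled by finitely many derivatives of $A$
  \cite[Chapter~VI]{Ste93}.
  In the flat case $K_1 = - \frac{2i}{\pi} e^{-i\omega}$, so the kernel of $T$ is
  $-i / (\pi r)$, that is, $T^\flat = -2i |D|^{-1}$.
  We conclude that $T \to T^\flat$ in norm, as operators from functions in
  $H^{\nu - 1}$ supported in any fixed disc to $H^\nu(B)$.
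  We take $\nu = k + 5$.

  Let $\mathcal{E}$ be a bounded extension operator from $H^\nu(B)$ to functions
  supported in $|z| \leq 11$.
  Let $0 \leq \chi_R \leq 1$ be a smooth, compactly supported function equal to $1$
  on $|z| \leq R$, and put $S = \frac{i}{2} \chi_R |D| \mathcal{E}$.
  On $B$ we have
  \begin{equation}
    T^\flat S u = u - |D|^{-1} (1 - \chi_R) |D| \mathcal{E} u .
  \end{equation}
  For $|z| \geq 20$ we have $|(|D| \mathcal{E} u)(z)| \leq C |z|^{-3} \| u \|_{H^\nu}$,
  so the last term is $O(R^{-2}) \| u \|_{H^\nu}$ in $H^\nu(B)$.
  Fixing $R$ large and then taking $\epsilon$ small, we find that $TS$ is invertible
  on $H^\nu(B)$, with uniformly bounded inverse.
  Thus $\psi := - S (TS)^{-1} \mathcal{D} w^*$ tends to $0$ in
  $H^{\nu - 1} \subset C^{k+2}$, and $(w^* + w[\psi])_+$ is a chiral first integral
  over $B$.
  Projecting onto positive modes and extending to $\Disc$ cost at most two
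  derivatives, so it converges to $w^\flat$ in the required sense.
\end{proof}

\section{Propagation of Chirality}

In the flat plane, the restrictions of $P^\flat$ and $W^\flat$ to a horizontal line
determine the position along that line by a rational formula.
The Weierstrass theorem then provides a large supply of test functions on the
line, all of which extend to chiral first integrals.
We now show that the same is true along a geodesic of a nearly flat family, even
though nothing depends analytically on the position.

\subsection{Approximation Along a Geodesic}

We first need a lemma from complex analysis.
It relies on the following form of H\"ormander's theorem
\cite[Theorem~4.4.2]{Hor90}.
If $\varrho$ is plurisubharmonic on a bidisc and $\alpha$ is a
$\bar\partial$-closed $(0,1)$-form there, then $\bar\partial u = \alpha$ has a
solution with $\int |u|^2 e^{-\varrho} \leq C \int |\alpha|^2 e^{-\varrho}$,
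where $C$ depends only on the bidisc.

\begin{lemma}
  \label{lem:approximation}
  There is a $\delta > 0$ with the following property.
  Let $\Psi: [-2, 2] \times \Disc \to \C^2$ be holomorphic in its second variable,
  and within $\delta$ of the inclusion $(s, \mu) \mapsto (s, \mu)$ in $C^{12}$.
  Then $s$ and $\mu$ are uniform limits, on $[-1, 1] \times \Disc$, of polynomials in
  the components of $\Psi$.
\end{lemma}

\begin{proof}
  Extend $\Psi$ to $|\mu| \leq 2$, keeping it within $C\delta$ of the inclusion in
  $C^{12}$, and then to $\zeta = s + it$, $|t| \leq 2$, by
  \begin{equation}
    \Psi(s + it, \mu) := \sum_{j = 0}^{5} \frac{(it)^j}{j!} \partial_s^j \Psi(s, \mu).
  \end{equation}
  The result is within $C\delta$ of the identity in $C^3$.
  Put $d = |t| + (|\mu| - 1)_+$.
  We have $\partial_{\bar\zeta} \Psi = \frac{1}{2} (it)^5 \partial_s^6 \Psi / 5!$,
  while $\partial_{\bar\mu} \Psi$ vanishes for $|\mu| \leq 1$.
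  By Taylor's theorem,
  \begin{equation}
    \label{eq:almost-holomorphic}
    |\bar\partial \Psi| \leq C \delta d^5, \qquad
    |\nabla \bar\partial \Psi| \leq C \delta d^4 .
  \end{equation}
  The inverse $\Phi = \Psi^{-1}$ is defined on the bidisc $\Delta$ of radius $3/2$.
  Since $\bar\partial \Phi$ is a smooth function of the Jacobian of $\Psi$ which
  vanishes when $\bar\partial \Psi = 0$, the map $\Phi$ also satisfies
  \eqref{eq:almost-holomorphic}, with $d \circ \Phi$ in place of $d$.

  Consider the function
  \begin{equation}
    \varrho_0(\zeta, \mu) = t^2 \left( 1 + \tfrac{1}{16} |\mu|^2 \right)
      + (|\mu|^2 - 1)_+^4,
  \end{equation}
  which satisfies $c d^4 \leq \varrho_0 \leq C d^2$.
  For $|\mu| \leq 2$, its Levi form on a vector $\xi$ is at least
  \begin{equation}
    \tfrac{1}{2} |\xi_1|^2 - \tfrac{1}{4} |t| |\xi_1| |\xi_2|
      + \left( \tfrac{1}{16} t^2 + 12 (|\mu| - 1)_+^2 \right) |\xi_2|^2
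    \geq c d^2 |\xi|^2 .
  \end{equation}
  The Levi form of $\varrho := \varrho_0 \circ \Phi$ on $\xi$ differs from that of
  $\varrho_0$ on $\partial\Phi(\xi)$ by at most
  $C (|\bar\partial \Phi| + |\nabla \bar\partial \Phi|) |\xi|^2
   \leq C \delta d^4 |\xi|^2$.
  Hence $\varrho$ is plurisubharmonic on $\Delta$ if $\delta$ is small.

  Let $\Phi_j$ be a component of $\Phi$.
  For $\lambda$ large, H\"ormander's theorem gives $u_\lambda$ with
  $\bar\partial u_\lambda = \bar\partial \Phi_j$ and
  \begin{equation}
    \int_\Delta |u_\lambda|^2 e^{-\lambda \varrho}
      \leq C \sup \left( d^{10} e^{-c \lambda d^4} \right)
      \leq C \lambda^{-5/2}.
  \end{equation}
  Let $q \in \Psi([-1, 1] \times \Disc)$, so that $d \circ \Phi$ vanishes at $q$.
  On the ball of radius $r = \lambda^{-1/2}$ about $q$ we then have
  $\lambda \varrho \leq C$.
  The standard interior estimate on this ball \cite[Lemma~4.4]{HW68} gives
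  \begin{equation}
    |u_\lambda(q)|
      \leq C \left( r^{-2} \| u_\lambda \|_{L^2} + r \sup |\bar\partial u_\lambda| \right)
      \leq C \lambda^{-1/4}.
  \end{equation}
  Thus the holomorphic functions $\Phi_j - u_\lambda$ converge uniformly to $\Phi_j$
  on $\Psi([-1, 1] \times \Disc)$, and they may be replaced by Taylor polynomials.
  As $\Phi \circ \Psi = (s, \mu)$, this proves the claim.
\end{proof}

Now take a nearly flat family and a point
$(x_1, y_1) \in [-1, 1] \times [-\frac{1}{4}, \frac{1}{4}]$.
The geodesic which passes horizontally through this point is a graph
$s \mapsto (s, \eta(s))$, and $\eta \to y_1$ in $C^\infty([-2, 2])$.
Restricting $P$ and $W$ to it gives functions of
$(s, \mu) \in [-2, 2] \times \Disc$.
All estimates below are uniform in $(x_1, y_1)$.

\begin{proposition}
  \label{prop:density}
  Let $F(s, \mu)$ be continuous on $[-1, 1] \times S^1$, and suppose that
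  \begin{equation}
    \int_{-1}^1 \oint F \, \mathcal{Q}(W, P) \,\dd s = 0
  \end{equation}
  for every polynomial $\mathcal{Q}$.
  Then $\oint F(s, \cdot) \mu^n = 0$ for all $s$ and all $n \geq 0$.
\end{proposition}

\begin{proof}
  Let $\mu_*(s) \in S^1$ be the direction of the geodesic itself, so that
  $\mu_* \to 1$.
  As $P$ and $W$ are first integrals, their values $P_*$ and $W_*$ at
  $(s, \mu_*(s))$ do not depend on $s$.
  We may write
  \begin{equation}
    P - P_* = (\mu - \mu_*) \hat{P}, \qquad
    \hat{P} = \int_0^1 (\partial_\mu P)(s, \mu_* + \tau(\mu - \mu_*)) \,\dd\tau,
  \end{equation}
  and likewise $W - W_* = (\mu - \mu_*) \hat{W}$.
  By \eqref{eq:flat}, $\hat{P} \to 1$ and $\hat{W} \to (s - i y_1) / 2i$ in $C^{k-1}$.
  Hence
  \begin{equation}
    Z := 2i \, \frac{W - W_*}{P - P_*} + i y_1 = 2i \, \frac{\hat{W}}{\hat{P}} + i y_1
  \end{equation}
  is holomorphic in $\mu$ and converges to $s$ in $C^{k-1}$.
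  Lemma~\ref{lem:approximation} therefore applies to $\Psi = (Z, P)$.

  It remains to deal with the denominator.
  Since $\mathrm{Re}((\mu - \mu_*)/\mu_*) \leq 0$ on $\Disc$, the values of
  $P - P_*$ lie in a bounded part of the sector $|\arg| \geq \pi/4$.
  For $\tau > 0$, Runge's theorem then shows that $(P - P_* - \tau)^{-1}$ is a uniform
  limit of polynomials in $P$.
  Moreover $|P - P_*| \leq \sqrt{2}\, |P - P_* - \tau|$.
  So the functions
  \begin{equation}
    Z_\tau := 2i \, \frac{W - W_*}{P - P_* - \tau} + i y_1
  \end{equation}
  are uniform limits of polynomials in $W$ and $P$, they are bounded uniformly in
  $\tau$, and they tend to $Z$ as $\tau \to 0$ wherever $\mu \neq \mu_*(s)$.
  By dominated convergence, $F$ annihilates all polynomials in $Z$ and $P$.
  By Lemma~\ref{lem:approximation} it annihilates every $s^j \mu^n$, and the claim
  follows from the Weierstrass theorem.
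\end{proof}

\subsection{The Propagation Theorem}

Let $Q = [-1, 1] \times [-1, \frac{1}{2}]$, and let $\partial' Q$ be the union of its
left, right and lower sides.
We make no assumption on the upper side.

\begin{theorem}
  \label{thm:propagation}
  Take a nearly flat family with $\Gamma^i_{ij} = 0$.
  Let $U$ be a continuous function of weight $m$ over a neighbourhood of $Q$, such
  that the distribution $XU$ is locally bounded and is chiral almost everywhere.
  If $U$ is chiral on $\partial' Q$, then it is chiral on
  $[-1, 1] \times [-\frac{1}{4}, \frac{1}{4}]$.
\end{theorem}

\begin{proof}
  For a polynomial $\mathcal{Q}$, the function $\kappa = e^{m+3} \mathcal{Q}(W, P)$
  is a chiral first integral of weight $-m - 3$.
  We define a continuous vector field on a neighbourhood of $Q$ by
  \begin{equation}
    J^i(z) := \oint v^i \, U \kappa .
  \end{equation}
  By (C1) and (C2), $J$ vanishes on $\partial' Q$.
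  As $\Gamma$ is trace-free, we have
  \begin{equation}
    (XU) \kappa = X(U \kappa)
      = \partial_{x^i} \left( v^i U \kappa \right)
        - \partial_{v^i} \left( \Gamma^i_{jk} v^j v^k \, U \kappa \right).
  \end{equation}
  The last term is the divergence of a vector field in $v$ which is homogeneous of
  degree $-1$.
  The flux of such a field through a circle is independent of the radius, so this
  term integrates to zero over $|v| = 1$.
  The left-hand side is chiral of weight $-2$, so it also integrates to zero.
  Hence $\mathrm{div}\, J = 0$ in the sense of distributions.

  Choose a point of $[-1, 1] \times [-\frac{1}{4}, \frac{1}{4}]$, and let
  $y = \eta(x)$ be the horizontal geodesic through it.
  Applying the divergence theorem to the part of $Q$ below this geodesic gives
  \begin{equation}
    \int_{-1}^1 \oint \left( v^2 - \eta'(s) v^1 \right) U e^{m+3} \,
      \mathcal{Q}(W, P) \,\dd s = 0 .
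  \end{equation}
  By Proposition~\ref{prop:density} and (C2), the function
  $(v^2 - \eta' v^1) U e^{m+3}$ is chiral at every point of the geodesic.
  As both $e$ and $1/e$ are chiral, the same holds for $(v^2 - \eta' v^1) U$.

  Finally, $v^2 - \eta' v^1$ is a non-zero multiple of $\bar{v} (\mu - \mu_*)$.
  If we write $\bar{v}^{-m} U = \sum_n u_n \mu^n$, we thus have
  $u_{n-1} = \mu_* u_n$ for all $n < 0$.
  Since $|\mu_*| = 1$ and $u_n \to 0$ as $n \to -\infty$, all these coefficients
  vanish.
\end{proof}

\section{Local Rigidity}

Let $g$ be a smooth Riemannian or Lorentzian metric on a surface, let $\cO$ be an
open region with smooth boundary, and let $p \in \partial\cO$.

\begin{definition}
  The region $\cO$ is \emph{strictly convex} at $p$ if, writing it locally as
  $\{ r > 0 \}$ with $\dd r \neq 0$, the Hessian of $r$ is negative on the non-zero
  vectors tangent to $\partial\cO$ at $p$.
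  A \emph{chord} is a geodesic segment with its endpoints on $\partial\cO$ and its
  interior in $\cO$.
  A property holds for all \emph{short} chords if it holds for all those contained
  in some neighbourhood of $p$.
\end{definition}

\subsection{Rescaling at a Convex Point}
\label{sec:rescaling}

Suppose that $\cO$ is strictly convex at $p$.
Choose normal coordinates at $p$ such that $|\det g(p)| = 1$ and
$\cO = \{ y > c x^2 + O(x^3) \}$, where $c > 0$.
Replacing $y$ by $\int_0^y \sqrt{|\det g|} \,\dd y$ changes the chart only at third
order.
It makes $|\det g| = 1$, and hence $\Gamma^i_{ij} = 0$.

We now substitute $(x, y) \mapsto (\epsilon x, c \epsilon^2 y)$.
Every symbol other than $\Gamma^2_{11}$ acquires a positive power of $\epsilon$, while
$\Gamma^2_{11}$ vanishes at $p$.
So all of them tend to $0$ in $C^\infty$ on compact sets.
Multiplying them by a fixed cutoff, equal to $1$ on $B$, gives a nearly flat family
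with $\Gamma^i_{ij} = 0$.
At the same time, $\partial\cO$ converges to the parabola $y = x^2$.
In particular, a geodesic meets it at most twice in $B$.

Let $\mathcal{R} = (-2, 2) \times (-2, 1)$ and $E = \mathcal{R} \setminus \overline{\cO}$.
Note that $\partial' Q \subset E$.
If $\gamma$ is the geodesic with initial data $(z, v)$, we call $t_0 \in \R$ an
\emph{exit time} if $\gamma(t_0) \in E$ and $\gamma$ remains in $\mathcal{R}$ between
the times $0$ and $t_0$.
We shall use two facts.
\begin{itemize}
  \item[(E1)] Every $(z, v)$ over a fixed neighbourhood of $Q$ has an exit time, which
        can be chosen locally constant in $(z, v)$ and $\epsilon$.
        Indeed, a straight line followed in a direction of non-increasing $y$
        reaches $|x| = \frac{3}{2}$ or $y = -\frac{3}{2}$ at a point well below
        the parabola.
  \item[(E2)] Between two exit times, $\gamma$ either avoids $\cO$ or crosses it along
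        a single chord, which is short if $\epsilon$ is small.
\end{itemize}

\subsection{The Local Ray Transform}

We identify a symmetric covariant $m$-tensor $f$ with the polynomial
$f(v, \ldots, v)$.
Then $X$ acts on tensors as the symmetrised covariant derivative.

\begin{theorem}
  \label{thm:ray}
  Let $\cO$ be strictly convex at $p$, and let $f$ be a continuous symmetric
  $m$-tensor field on $\overline{\cO}$ whose integral along every short chord
  vanishes.
  If $m = 0$, then $f = 0$ near $p$.
  If $m \geq 1$, then $f = Xu$ near $p$ in the sense of distributions, where $u$ is a
  continuous symmetric $(m-1)$-tensor field which vanishes on $\partial\cO$.
\end{theorem}

\begin{proof}
  We may assume that $f$ is real.
  Extend it by zero, rescale as above, and set
  \begin{equation}
    U(z, v) := \int_{t_0}^{0} f(\dot\gamma(t)) \,\dd t,
  \end{equation}
  where $t_0$ is an exit time.
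  By (E2) and the hypothesis, the choice of $t_0$ is irrelevant.
  Thus $U$ has weight $m - 1$ and vanishes over $E$.
  By (E1) it satisfies $XU = f$, and it is continuous because geodesics meet
  $\partial\cO$ at most twice.
  As $f$ is chiral, Theorem~\ref{thm:propagation} shows that $U$ is chiral near $p$.
  The claim now follows from (C3).
\end{proof}

\subsection{Reconstructing Points from Geodesics}

We now come to the non-linear problem.
Equal scattering data identify the geodesics of two metrics with one another.
As in \cite[\S 2]{CRV22}, we turn this into a map of points by intersecting two
geodesics.
The difficulty is to show that all the \emph{other} geodesics of a pencil pass
through the same intersection, and this is where chirality is needed.

\begin{theorem}
  \label{thm:scattering}
  Let $g$ and $\tg$ be smooth metrics near $p$, both Riemannian or both Lorentzian,
  which agree outside $\cO$, and let $\cO$ be strictly convex at $p$.
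  Suppose that, for every short $g$-chord, the $\tg$-geodesic with the same initial
  point and direction first returns to $\partial\cO$ at the same point, and with
  the same direction.
  Then there is a diffeomorphism $\varphi$ between neighbourhoods of $p$, equal to the
  identity outside $\cO$, such that $\varphi^* \tg = g$.
\end{theorem}

\begin{proof}
  The two metrics agree to infinite order at $p$, so the rescaling of
  Section~\ref{sec:rescaling} also turns the connection of $\tg$ into a nearly flat
  family, which need not be trace-free.
  We mark the objects associated to it with a tilde.

  \emph{The identification of geodesics.}
  For $(z, v)$ over a neighbourhood of $Q$, let $\sigma(z, v)$ be the oriented
  $\tg$-geodesic with tangent vector $\dot\gamma(t_0)$, where $\gamma$ is the
  $g$-geodesic and $t_0$ is an exit time.
  By (E2) and the hypothesis, this does not depend on $t_0$.
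  The cutoff plays no role here.
  Indeed, a chord in $\mathcal{R}$ has its endpoints in $|x| \leq 1 + o(1)$, so the
  corresponding $\tg$-geodesic is close to a line which lies below the parabola at
  $x = \pm 2$, and it returns to $\partial\cO$ without leaving $B$.
  The map $\sigma$ is smooth and constant along $g$-geodesics.
  By (E1), in the coordinates $(\widetilde\Theta, \tilde{b})$ we have
  \begin{equation}
    \label{eq:sigma}
    \sigma(z, e^{i\theta}) \to \left( \theta, \, \mathrm{Im}(\bar{z} e^{i\theta}) \right)
    \quad \text{in } C^\infty .
  \end{equation}

  Each $\tg$-geodesic meets $B$ in a connected set, so
  $F := (\widetilde{P}, \widetilde{W})$ may be regarded as a function of
  $(\Theta, b)$ for $|b| \leq 5$.
  It converges in $C^k$ to $(e^{2i\Theta}, b e^{i\Theta})$.
  The components of $F \circ \sigma$ are first integrals of weight $0$ for $g$.
  Over $E$ they coincide with $\widetilde{P}$ and $\widetilde{W}$, so they are chiral
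  there.
  By Theorem~\ref{thm:propagation}, $F \circ \sigma$ is chiral for
  $|z| < \frac{1}{4}$.

  \emph{Pencils are sent to pencils.}
  Let $|z| < \delta$, where $\delta$ is a small constant to be fixed before
  $\epsilon$, and put $c(\theta) = \sigma(z, e^{i\theta})$.
  Let $\varphi(z)$ be the intersection of the $\tg$-geodesics $c(0)$ and $c(\pi/2)$.
  By \eqref{eq:sigma} and the implicit function theorem, $\varphi$ is smooth and
  converges to the identity in $C^1$.
  It is therefore a diffeomorphism onto its image, and it is the identity on $E$.

  We parametrise the pencil of $\varphi(z)$ by
  $\tilde{c}(\theta) = (\widetilde\Theta, \tilde{b})(\varphi(z), A e^{i\theta})$.
  Here $A \in \mathrm{SL}_2(\R)$ is chosen, close to the identity, such that the first
  coordinates of $c$ and $\tilde{c}$ agree at $\theta = 0, \pi/4, \pi/2$.
  This is possible because a projective map of the circle of directions can be
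  prescribed at three points.
  The difference $D = (D_1, D_2) = c - \tilde{c}$ is real.
  Its first component has only even Fourier modes and its second has only odd ones.
  By the choice of $\varphi(z)$ and $A$,
  \begin{equation}
    \label{eq:normalisation}
    D_1(0) = D_1(\tfrac{\pi}{4}) = D_1(\tfrac{\pi}{2}) = 0, \qquad
    D_2(0) = D_2(\tfrac{\pi}{2}) = 0 .
  \end{equation}
  We have shown that $F \circ c$ has no negative modes, and by (C4) neither has
  $F \circ \tilde{c}$.
  On the other hand,
  \begin{equation}
    F \circ c - F \circ \tilde{c} = M D, \qquad
    M = \int_0^1 \dd F(\tilde{c} + \tau D) \,\dd\tau
      = \begin{pmatrix} 2i e^{2i\theta} & 0 \\ 0 & e^{i\theta} \end{pmatrix} + M',
  \end{equation}
  where $\| M' \|_{C^1} \leq \delta' := C \delta + o(1)$.
  Hence the negative modes of $e^{2i\theta} D_1$ and of $e^{i\theta} D_2$ have
  $H^1$ norm at most $C \delta' \| D \|_{H^1}$.
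  As $D$ is real, it follows that, up to errors of this size,
  \begin{equation}
    D_1 = a_0 + a_1 \cos 2\theta + a_2 \sin 2\theta, \qquad
    D_2 = a_3 \cos\theta + a_4 \sin\theta .
  \end{equation}
  The five conditions \eqref{eq:normalisation} are continuous on $H^1$ and determine
  these five coefficients.
  Therefore $\| D \|_{H^1} \leq C \delta' \| D \|_{H^1}$, and $D = 0$ once $\delta$
  and $\epsilon$ are small.

  Thus $\sigma(z, v)$ passes through $\varphi(z)$ for every $v$.
  As $\sigma$ is constant along $g$-geodesics, $\varphi$ maps $g$-geodesics into
  $\tg$-geodesics.

  \emph{The metric.}
  We have found that $g$ and $\hat{g} := \varphi^* \tg$ have the same unparametrised
  geodesics, and we finish with a classical argument.
  Their connections satisfy $\hat\nabla_v v = \nabla_v v + 2 \alpha(v) v$ for a
  one-form $\alpha$, and taking a trace gives
  $\alpha = \frac{1}{6} \dd \log |\det \hat{g} / \det g|$.
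  Along a $g$-geodesic, the derivative of $\hat{g}(v, v)$ is
  $4 \alpha(v) \hat{g}(v, v)$.
  Hence
  \begin{equation}
    \left| \frac{\det g}{\det \hat{g}} \right|^{2/3} \hat{g}(v, v) - g(v, v)
  \end{equation}
  is a first integral for $g$, and it vanishes over $E$.
  From each point near $p$, an open set of directions leads to $E$ within
  $|z| < \delta$, so this quadratic form vanishes near $p$.
  Taking determinants gives $|\det \hat{g}| = |\det g|$, and so $\hat{g} = g$.
\end{proof}

In Riemannian signature, the assumption that the metrics agree outside $\cO$ can be
removed by a known result.
If two metrics have the same boundary distances near a strictly convex point, then
in their boundary normal coordinates they agree to infinite order along the boundary
near that point
(\cite[Theorem~2.1]{LSU03}, in the local form used in \cite{SUV21}).

\begin{corollary}
  \label{cor:riemannian}
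  Let $g$ and $\tg$ be smooth Riemannian metrics on a compact surface $N$ whose
  boundary is strictly convex at $p$ for both.
  If their distance functions agree on pairs of boundary points near $p$, then
  $\varphi^* \tg = g$ near $p$, for a local diffeomorphism $\varphi$ which fixes
  $\partial N$ pointwise.
\end{corollary}

\begin{proof}
  After identifying boundary normal coordinates, the two metrics admit a common
  smooth extension across $\partial N$ near $p$.
  For either metric, nearby boundary points are joined by a short chord which realises
  their distance.
  The derivatives of the distance give the tangential components of its unit tangent
  vectors at both ends, and hence these vectors themselves.
  So Theorem~\ref{thm:scattering} applies.
\end{proof}

\section{Time Separation in 2d Spacetimes}

Recall that the \emph{time separation} $d(q, q')$ is the supremum of the lengths of
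future-directed causal curves from $q$ to $q'$, and is zero if there are none.
In a globally hyperbolic spacetime, a positive time separation is attained by a
timelike geodesic, and an inextensible causal curve eventually leaves every compact
set in both directions \cite{BEE96}.

\begin{theorem}
  \label{thm:lorentzian}
  Let $g$ and $\tg$ be smooth, globally hyperbolic Lorentzian metrics on $\R^2$ which
  agree, together with their time-orientations, outside a compact set $K$.
  Suppose that no timelike geodesic of $g$ has conjugate points.
  If $d(q, q') = \tilde{d}(q, q')$ for all $q, q' \notin K$, then
  $\varphi^* \tg = g$ for a diffeomorphism $\varphi$ which is the identity outside a
  compact set.
\end{theorem}

By \cite{BS05} we may choose global coordinates $(t, x)$ such that, for $g$, the vector
$\partial_t$ is timelike and the level sets of $t$ are spacelike Cauchy surfaces.
We enlarge $K$ to a closed rectangle contained in $|t| < T$, and write
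$\Sigma = \{ t = -T \}$.

\subsection{The Conformal Class}

The two null geodesics through an event meet $\Sigma$ once each, which defines a map
$\pi = (\pi_\ell, \pi_r): \R^2 \to \Sigma \times \Sigma$.
If we use the two factors as null coordinates (reversing one of them), then $\pi$ is a
conformal embedding onto an open, causally convex subset of the Minkowski plane
(see \cite[\S 2]{CRV22}, which builds on \cite{BGS22}).
This gives a short proof of the following analogue of a result of \cite{ADH96}.

\begin{proposition}
  \label{prop:conformal}
  There is a diffeomorphism $\varphi$, equal to the identity outside $K$, such that
  $\varphi^* \tg = \Omega^2 g$ for a smooth function $\Omega > 0$.
\end{proposition}

\begin{proof}
  Both ends of an inextensible $\tg$-causal curve lie outside $K$, where they are
  $g$-causal.
  Such a curve therefore crosses $\Sigma$, and it does so only once, since $t$
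  increases along it near $\Sigma$.
  Hence $\Sigma$ is also a Cauchy surface for $\tg$, and we obtain a second embedding
  $\tilde\pi$.

  On $\Sigma$ and in its past we clearly have $\pi = \tilde\pi$.
  For $q'$ in the future of $\Sigma$, the points $\pi_\ell(q')$ and $\pi_r(q')$ are the
  endpoints of the interval $\{ q \in \Sigma \,|\, d(q, q') > 0 \}$.
  Thus $\pi = \tilde\pi$ outside $K$, and by continuity on $\partial K$.
  The discs $\pi(K)$ and $\tilde\pi(K)$ are then bounded by the same Jordan curve, so
  they coincide.
  We may take $\varphi = \tilde\pi^{-1} \circ \pi$.
\end{proof}

\subsection{The Conformal Factor}

To apply our local result to $\Omega$, we need to know how $\tg$ scatters timelike
geodesics, and we need a point at which the support of $\Omega - 1$ can be approached
from outside.

\begin{lemma}
  \label{lem:scattering}
  Let $\gamma$ be an inextensible timelike $g$-geodesic.
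  Its parts in $t < -T$ and in $t > T$ lie on a single $\tg$-geodesic.
\end{lemma}

\begin{proof}
  Every inextensible timelike $g$-geodesic is a graph $x = \xi(t)$ over all of $\R$.
  For geodesics leaving a fixed point, the absence of conjugate points means that the
  position at a fixed later time has non-zero derivative with respect to the initial
  rapidity.
  So chronologically related points $q, q'$ are joined by exactly one $g$-geodesic.
  It maximises length and depends smoothly on its endpoints.
  Hence $d$ is smooth near $(q, q')$, and by the first variation formula its
  differential determines the unit tangent vectors of this geodesic at both ends.

  Take $q, q'$ on the two parts of $\gamma$, and let $\tilde\gamma$ be a maximising
  $\tg$-geodesic between them.
  For a point $q''$ on $\tilde\gamma$ shortly after $q$, the inequality
  $\tilde{d}(\cdot, q') \geq \tilde{d}(\cdot, q'') + \tilde{d}(q'', q')$ holds near $q$,
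  with equality at $q$.
  Both sides are smooth there, as $\tilde{d} = d$ near $(q, q')$, so their
  differentials at $q$ agree.
  Thus $\tilde\gamma$ and $\gamma$ have the same tangent at $q$, and in the same way at
  $q'$.
\end{proof}

\begin{lemma}
  \label{lem:exposed}
  Let $S \subset \{ |t| < T \}$ be compact and non-empty.
  There are a point $p \in S$ and a region $\cO$ with the following properties.
  The boundary of $\cO$ is timelike and strictly convex at $p$, the set $S$ lies in
  $\overline{\cO}$ near $p$, and every short chord extends to an inextensible timelike
  geodesic which meets $S$ only within that chord.
\end{lemma}

\begin{proof}
  Let $x = \xi_a(t)$ be the geodesic leaving $(-T, a)$ in the direction $\partial_t$,
  and consider the continuous function $a \mapsto \min_{(t, x) \in S} (x - \xi_a(t))$.
  The set $J^-(S) \cap \Sigma$ is compact.
  If $a$ lies to its left, then $\xi_a$ meets none of the vertical segments joining $S$
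  to $\Sigma$, so the function is positive.
  Likewise it is negative if $a$ lies to the right.
  At a zero we obtain a timelike geodesic $\gamma$ which meets $S$ and has all of $S$
  on one side.

  Take Fermi coordinates $(\tau, n)$ along the part of $\gamma$ with
  $|t| \leq T + 1$, such that $n \geq 0$ on $S$.
  Nearby geodesics satisfy $n'' + V(\tau) n = O(n^2 + n'^2)$, where
  $n'' + V n = 0$ is the Jacobi equation.
  As there are no conjugate points, this equation has a positive solution $j$ on our
  segment.
  In the coordinates $s = \int j^{-2} \,\dd\tau$ and $y = n / j$, with $s$ normalised
  affinely to range over $[-1, 1]$, the geodesic equation becomes
  \begin{equation}
    \label{eq:tube}
    \frac{\dd^2 y}{\dd s^2} = O\left( y^2 + \Big( \frac{\dd y}{\dd s} \Big)^2 \right).
  \end{equation}

  Fix a thin tube about the segment, and let $\kappa > 0$ be small.
  Let $c$ be the minimum of $y - \kappa s^2$ over the part of $S$ in the tube, attained
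  at $p$, and put $\cO = \{ y > c + \kappa s^2 \}$.
  Then $-\kappa \leq c \leq 0$, and $p$ lies in the interior of the tube.
  At $p$, both the height and the slope of $\partial\cO$ are $O(\kappa)$.
  The same is true of any short chord, as these are almost tangent to $\partial\cO$.
  By \eqref{eq:tube}, the geodesic extending such a chord is timelike, runs through the
  whole tube, and has $\dd^2 y / \dd s^2 = O(\kappa^2)$.
  So $y - c - \kappa s^2$ is strictly concave along it, and is negative outside the
  chord.
  The same estimate for the tangent geodesic at $p$ shows that $\cO$ is strictly convex
  there.
  Finally, $S$ lies in $\overline{\cO}$ within the tube, and beyond the ends of the tube
  the geodesic has $|t| > T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lorentzian}]
  By Proposition~\ref{prop:conformal} we may assume that $\tg = \Omega^2 g$, with
  $\Omega = 1$ outside $K$.
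  Suppose that $S = \mathrm{supp}\,(\Omega - 1)$ is not empty, and choose $p$ and $\cO$
  as in Lemma~\ref{lem:exposed}.
  Near $p$, the two metrics agree outside $\cO$.

  Consider a short $g$-chord, running to the future from $q$ to $q'$.
  The two rays which prolong it avoid $S$, except possibly at $q$ and $q'$, so they are
  also geodesics of $\tg$.
  By Lemma~\ref{lem:scattering} they lie on a single $\tg$-geodesic.
  Between $q$ and $q'$, this geodesic is confined to $J^+(q) \cap J^-(q')$, which
  shrinks to $p$ with the chord.
  It therefore has no other intersection with $\partial\cO$ there, and the hypothesis of
  Theorem~\ref{thm:scattering} is satisfied.

  We obtain a local isometry $\varphi$ from $g$ to $\Omega^2 g$ which is the identity
  outside $\cO$.
  Being conformal for $g$, it maps null geodesics to null geodesics.
  As $\partial\cO$ is timelike, both null geodesics through any point near $p$ contain
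  arcs outside $\cO$.
  Hence $\varphi$ preserves each of them and fixes their intersection.
  Thus $\varphi$ is the identity and $\Omega = 1$ near $p$, which contradicts $p \in S$.
\end{proof}

\begin{remark}
  The linear statement follows in the same way.
  In a globally hyperbolic plane without timelike conjugate points, a continuous,
  compactly supported function $f$ whose integrals along all timelike geodesics vanish
  is zero.
  Otherwise, Lemma~\ref{lem:exposed} applied to $S = \mathrm{supp}\, f$ would contradict
  Theorem~\ref{thm:ray}.
\end{remark}

\begin{remark}
  Theorem~\ref{thm:lorentzian} fails on the cylinder $\R \times S^1$.
  Consider $h(t) (\dd t^2 - \dd x^2)$, where $h > 0$ and $h = 1$ for $|t| \geq 1$.
  A timelike geodesic with momentum $\lambda$ crosses the slab $|t| \leq 1$ with
  displacement $\int \lambda (\lambda^2 + h)^{-1/2} \,\dd t$ and length
  $\int h (\lambda^2 + h)^{-1/2} \,\dd t$.
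  The displacement is strictly increasing in $\lambda$, so there are no timelike
  conjugate points.
  Both integrals are unchanged if $h(t)$ is replaced by $h(-t)$, hence so is the time
  separation outside the slab.
  But a conformal map which is the identity in the far past is the identity everywhere,
  so no isometry of the required kind exists unless $h$ is even.
  What fails is Lemma~\ref{lem:exposed}, as every inextensible timelike geodesic crosses
  the slab.
\end{remark}

\section*{Conclusions and Outlook}

We have seen that the space of geodesics of a smooth surface carries enough complex
structure to take the place of analyticity of the metric.
The property of geodesics which makes this possible is that the vector field
\eqref{eq:spray} is polynomial in the velocity, and so respects chirality.
An arbitrary smooth weight does not, which is consistent with the counterexample of
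\cite{Bom93}.

Our results concern uniqueness only.
The constants in Lemma~\ref{lem:approximation} could be followed through the argument,
and it would be interesting to know whether this yields logarithmic stability estimates.
It would also be useful to remove from Theorem~\ref{thm:lorentzian} the assumption that
the metrics match smoothly outside $K$.
At a spacelike boundary there are no short timelike chords, so this would require a new
method of boundary determination.

\end{document}
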